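\documentclass[10pt,letterpaper,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage[colorlinks,breaklinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newenvironment{notation}{\medskip\noindent$\triangleleft$ {\bf Notation:}}{$\triangleright$\medskip}

\newcommand{\bS}{\mathbf{S}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bSig}{\mathbf{\Sigma}}
\newcommand{\va}{\mathsf{a}}
\newcommand{\vb}{\mathsf{b}}
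\newcommand{\vc}{\mathsf{c}}
\newcommand{\vo}{\mathsf{o}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\eps}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Non-Gaussian Spin Transfer]{On the Non-Gaussian Statistics of Spin Transfer in the Discrete Landau--Lifshitz Magnet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The isotropic Landau--Lifshitz magnet in discrete space and time evolves by the re-factorization of elementary divisors. We consider the spin $J_t$ that crosses a bond of this chain in time $t$ at infinite temperature. Simulations show a distribution very close to Gaussian, and Krajnik, Ilievski and Prosen predicted that the central limit theorem nevertheless fails. We prove this prediction by showing that the probability of $J_t\ge at^{1/3}$ lies between $ce^{-Ca^{3/2}}$ and $Ce^{-ca^{3/2}}$, uniformly from typical fluctuations up to large deviations. Hence no limit law of $t^{-1/3}J_t$ is Gaussian, and both of its tails have the Kardar--Parisi--Zhang exponent $3/2$. We also deduce that the scaled cumulant generating function has a singularity of order $|\lambda|^3$ at the origin, and that the Lee--Yang zeros approach the origin at the rate $t^{-1/3}$.
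\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Integrable spin chains with rotational symmetry transport spin in an unusual way. At zero magnetization the spin correlations are observed to spread over distances of order $t^{2/3}$, with a profile that matches the stationary Kardar--Parisi--Zhang (KPZ) scaling function. This is seen in both quantum and classical chains, \cite{LZP19,DKSD19}, see the survey \cite{BGI21}. In \cite{KP20} \v{Z}.~Krajnik and T.~Prosen introduced a classical chain in discrete time as the simplest model of this behavior, and much of the later numerical work has been done on it.

The agreement with KPZ does not extend to the distribution of the \emph{spin transfer} across a bond, also called the full counting statistics. That distribution is symmetric, while the Baik--Rains law \cite{BR00} of a stationary KPZ interface is skewed. On the basis of simulations, Krajnik, E.~Ilievski and Prosen \cite{KIP22} predicted that the spin transfer is not asymptotically Gaussian and that its scaled cumulants diverge. The observed deviation from a Gaussian is very small, \cite{KSIP24}, and to our knowledge it has not been proved that it survives as $t\to\infty$.

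In this paper we prove that it does, for the chain of \cite{KP20}. Our main tool is the re-factorization of elementary divisors, which A.~Dzhamay \cite{Dzh08}, extending the work of J.~Moser and A.~Veselov \cite{MV91}, used to find the Lagrangians of discrete isospectral and isomonodromic systems. We apply it to long products of random divisors. This gives first an upper bound on the tails of the spin transfer, and then a matching lower bound, which is heavier than any Gaussian tail.

\subsection{The discrete Landau--Lifshitz magnet}\label{ssec:model}
Fix $\tau>0$. For unit vectors $\bS_1,\bS_2\in\mathbb{R}^3$ put $\varsigma^2=(1+\bS_1\cdot\bS_2)/2$ and
\begin{equation}\label{eq:map}
\Phi_\tau(\bS_1,\bS_2)=\frac{1}{\varsigma^2+\tau^2}
\bigl(\varsigma^2\bS_1+\tau^2\bS_2+\tau\,\bS_1\times\bS_2,\ \ \varsigma^2\bS_2+\tau^2\bS_1+\tau\,\bS_2\times\bS_1\bigr).
\end{equation}
This is again a pair of unit vectors, with the same sum. A configuration of the chain is a sequence of unit vectors $\bS_x$, $x\in\mathbb{Z}$. One time step consists of two half-steps: we apply $\Phi_\tau$ to all pairs of sites $(2n,2n+1)$, and then to all pairs $(2n-1,2n)$. The initial spins are independent and uniform on the sphere. This is the \emph{infinite temperature} state. It is stationary, and it is the only source of randomness.

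If $\bS_{2n}$ becomes $\bS'_{2n}$ in the first half-step, then the spin $\bS_{2n}-\bS'_{2n}$ has crossed the bond $(2n,2n+1)$ from left to right. Let $\bJ_t(n)\in\mathbb{R}^3$ be the sum of these vectors over the first $t$ steps, and let $J_t$ be the third component of $\bJ_t(0)$. The law of $\bJ_t(n)$ is rotation invariant and does not depend on $n$. In particular, $J_t$ is symmetric.

\subsection{The law of the spin transfer}\label{ssec:results}
In Theorem~\ref{thm:main} we show that there are positive constants $c$, $C$, $t_0$, depending only on $\tau$, such that
\begin{equation}\label{eq:main}
c\,e^{-Ca^{3/2}}\ \le\ \Prob\bigl(J_t\ge a\,t^{1/3}\bigr)\ \le\ C\,e^{-ca^{3/2}}
\qquad\text{for } t\ge t_0,\quad 0\le a\le c\,t^{2/3}.
\end{equation}
The scale $t^{1/3}$ corresponds to the dynamical exponent $3/2$. Our concern is the dependence on $a$, which shows that no limit law of $t^{-1/3}J_t$ is Gaussian. Since \eqref{eq:main} extends to transfers of order $t$, it also gives
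\begin{equation*}
\log \E\, e^{\lambda J_t}\ \asymp\ t^{2/3}\lambda^2+t|\lambda|^3,\qquad -1\le\lambda\le1 .
\end{equation*}
Moreover, the complex zero of $\E\,e^{\lambda J_t}$ nearest to the origin is at a distance of order $t^{-1/3}$, and the cumulants of $J_t$ are not all $O(t)$, see Corollary~\ref{cor:main}. This is the behavior called \emph{dynamical criticality} in \cite{KSIP24}.

We do not prove that the limit law is unique, and we do not find the sharp constant in \eqref{eq:main} or decide whether the fourth cumulant in particular is anomalous. Quantum chains and continuous time are not treated.

\subsection{Anomalous fluctuations in integrable chains}\label{ssec:earlier}
The scale $t^{1/3}$ was explained by a kinetic argument in \cite{GV19}, and conditional bounds on the exponent were obtained in \cite{Doy22}. The thermodynamics of the classical magnet was derived in \cite{BKI24}. The form of the distribution is still under discussion. The two-mode theory of \cite{DGV23} predicts a symmetrized KPZ law, but the kurtosis found in simulations \cite{KSIP24} and in an experiment on the quantum chain \cite{Ros24} differs from that prediction. On the other hand, many two-point quantities agree with KPZ, \cite{TTB25}. For a recent theoretical treatment see \cite{KUD26}. By \eqref{eq:main}, both tails of the spin transfer have the exponent of the heavier tail of the Baik--Rains law.

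Explicit non-Gaussian laws have been obtained in a different regime, where transport is diffusive. This includes single-file dynamics \cite{KSPIP22} and easy-axis chains \cite{YKBI26,IKFS26}. The rigorous work closest to ours in method is that of A.~Aggarwal and M.~Nicoletti \cite{AN26}, who determine the fluctuations of the Toda lattice by following the localized eigenvectors of its random Lax matrix. Here the spectrum fills a region of the complex plane, and we use potential theory instead of following individual eigenvalues.

\subsection{Re-factorization and subharmonic functions}\label{ssec:method}
The map \eqref{eq:map} is a real form of the interchange of two elementary divisors studied in \cite{Dzh08}. It therefore defines a flat $\operatorname{SL}_2(\mathbb{C})$-connection on the space-time lattice, depending on a spectral parameter $\eps$. The spin transfer is the derivative at $\eps=0$ of the holonomy in the time direction.

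The logarithm of the norm of any holonomy is subharmonic in $\eps$, a property familiar from \cite{CS83}. Up to local errors it equals the absolute value of the increment of a real potential $\phi$. We use this for all positions of one endpoint at once, and find that the increment of $\phi$ in time approximately satisfies
\begin{equation}\label{eq:pde}
\Delta f=2y^{-2}f,\qquad y=\Im\eps .
\end{equation}
This equation plays the role of the integral equations of generalized hydrodynamics, \cite{DSY18}, but we make no hydrodynamic assumption. The maximum principle for \eqref{eq:pde} gives the upper bound in \eqref{eq:main}.

For the lower bound we condition a window of length $\ell$ to have magnetization density $m$. This has probability about $e^{-m^2\ell}$. We prove that the window loses most of its spin in time $t=K\ell/m$, where $K$ is a constant. The transfer is then $m\ell$, and $m\ell=at^{1/3}$ gives $m^2\ell\asymp a^{3/2}$. The velocity scale $m$ was predicted in \cite{GVW19}, and changes of measure of the same size occur in stationary growth models, \cite{EJS20}.

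\subsection{Organization of the paper}
Section~\ref{sec:divs} collects the facts on products of random elementary divisors. The upper bound is proved in Section~\ref{sec:equil}. Section~\ref{sec:magn} treats the magnetized window and completes the proof of \eqref{eq:main} and of its consequences.

\section{Random Elementary Divisors}\label{sec:divs}

We identify $\bV\in\mathbb{R}^3$ with the matrix $-i\,\bV\cdot\boldsymbol{\sigma}$, where $\boldsymbol{\sigma}$ is the vector of Pauli matrices, so that $\bV_1\bV_2=-\bV_1\cdot\bV_2+\bV_1\times\bV_2$. A \emph{quaternion} is a matrix $\bP=a+\bV$ with $a\in\mathbb{R}$. We put $\bar{\bP}=a-\bV$ and $|\bP|^2=\bP\bar{\bP}$. Conjugation by a non-zero quaternion rotates $\bV$.

\begin{definition}
An \emph{elementary divisor} with the zero $\alpha\in\mathbb{C}\setminus\mathbb{R}$ is a matrix function $z+\bP$, where $\bP$ is a quaternion and $\det(z+\bP)=(z-\alpha)(z-\bar\alpha)$.
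\end{definition}

The matrix $\alpha+\bP$ has rank one, so $(z+\bP)/(z-\alpha)$ is an elementary divisor in the sense of \cite{Dzh08}. The divisors with a given zero form a sphere. Sending $\bP$ to the range of $\alpha+\bP$ identifies this sphere with $\mathbb{CP}^1$, compatibly with rotations.

\begin{notation}
Positive constants $c$, $C$ depend only on $\tau$ and may change from line to line, and $f\asymp g$ means $cg\le f\le Cg$. We write $\|\cdot\|$ for the Euclidean and operator norms and $\|\cdot\|_p$ for the $L^p$ norm of a random variable. Further, $y=\Im\eps$, $\D_r$ is the open disc of radius $r$ about $0$, and $\D_r^+$ is its open upper half. Lines in $\mathbb{C}^2$ are represented by unit vectors, with the distance $d(\bv,\bv')=|\det(\bv,\bv')|$.
\end{notation}

\subsection{The re-factorization map}\label{ssec:refact}
Part (i) of the next Lemma is a well-known formula, see e.g.~\cite{HSS13}. The Lax representation in part (iii) is due to \cite{KP20}.

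\begin{lemma}\label{lem:flip}
Let $z+\bP_1$ and $z+\bP_2$ be elementary divisors with $\bQ=\bP_2-\bar{\bP}_1\neq0$, and put $\bP_j'=\bQ\bP_j\bQ^{-1}$.
\begin{enumerate}[(i)]
\item $(z+\bP_2)(z+\bP_1)=(z+\bP_1')(z+\bP_2')$.
\item If $\bP_1$, $\bP_2$ are independent and uniform on their spheres, then so are $\bP_1'$, $\bP_2'$.
\item If $\bP_1=-\tau+\bS_1$ and $\bP_2=\tau+\bS_2$, then $\bP_1'=-\tau+\bS_2'$ and $\bP_2'=\tau+\bS_1'$, where $(\bS_1',\bS_2')=\Phi_\tau(\bS_1,\bS_2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The quaternion $\bQ$ differs from $\bP_1+\bP_2$ by a scalar, so it commutes with this sum. Also $\bQ\bP_1\bP_2=\bP_2\bP_1\bP_2-|\bP_1|^2\bP_2=\bP_2\bP_1\bQ$. This gives (i).

The map $(\bP_1,\bP_2)\mapsto(\bP_1',\bP_2')$ commutes with simultaneous rotations and sends each of their orbits to itself. Hence it preserves every rotation invariant law, which gives (ii).

In (iii) the vectors $\mathbf{m}=(\bS_1+\bS_2)/2$ and $\mathbf{d}=(\bS_1-\bS_2)/2$ anticommute, and $\bQ=2(\tau+\mathbf{m})$. Conjugation by $\bQ$ fixes $\mathbf{m}$ and sends $\mathbf{d}$ to
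\begin{equation*}
\frac{(\tau+\mathbf{m})^2\,\mathbf{d}}{\tau^2+\varsigma^2}=\frac{(\tau^2-\varsigma^2)\mathbf{d}-\tau\,\bS_1\times\bS_2}{\tau^2+\varsigma^2},
\end{equation*}
in agreement with \eqref{eq:map}.
\end{proof}

In particular, the spins are independent and uniform after every half-step.

\subsection{The holonomy}\label{ssec:holonomy}
Put $\eps=1/z$ and normalize the divisors to have determinant one:
\begin{equation*}
\bL^{\pm}(\bS)=\frac{1\pm\tau\eps+\eps\bS}{\sqrt{(1\pm\tau\eps)^2+\eps^2}}=\exp(\vartheta^\pm\bS),\qquad
\vartheta^\pm=\arctan\frac{\eps}{1\pm\tau\eps}=\eps\mp\tau\eps^2+O(\eps^3).
\end{equation*}
We work in a disc $\D_{r_0}$, where $r_0<(1+\tau^2)^{-1/2}$ is a sufficiently small constant. There $\bL^\pm$ is holomorphic, and it is unitary for real $\eps$. Lemma~\ref{lem:flip} gives
\begin{equation}\label{eq:LL}
\bL^+(\bS_2)\bL^-(\bS_1)=\bL^-(\bS_2')\bL^+(\bS_1').
\end{equation}
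At integer times we put $\bL_x=\bL^-(\bS_x)$ for even $x$ and $\bL_x=\bL^+(\bS_x)$ for odd $x$. Between the two half-steps the signs are reversed.

The \emph{vertex} $(n,t)$ is the bond $(2n,2n+1)$ at time $t$, and $\vo=(0,0)$. To the edge from $(n-1,t)$ to $(n,t)$ we assign the matrix $\bL_{2n}\bL_{2n-1}$. To the edge from $(n,t)$ to $(n,t+1)$ we assign $\bL^+(\bS'_{2n})\bL^-(\bS_{2n})^{-1}$. By \eqref{eq:LL}, the product along a path from $\va$ to $\vb$ depends only on the endpoints. We call it the \emph{holonomy} $\bT(\vb,\va)$. We have
\begin{equation}\label{eq:taylor}
\bT((0,t),\vo)=1-\eps\,\bJ_t(0)+O(\eps^2),\qquad
\bT((\ell,t),(0,t))=1+\eps\,\bSig_t+O(\eps^2),
\end{equation}
where $\bSig_t=\bS_1+\dots+\bS_{2\ell}$ at time $t$. The function $\log\|\bT\|$ is continuous, non-negative and subharmonic in $\D_{r_0}$. It vanishes on the real axis. It is invariant under $\eps\mapsto\bar\eps$, because $\bT(\bar\eps)^*=\bT(\eps)^{-1}$ and $\|\bT^{-1}\|=\|\bT\|$.

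\begin{lemma}\label{lem:schwarz}
If a holonomy has the expansion $\bT=1+\eps\bV+O(\eps^2)$, then $|\bV|\le 2r^{-3}\int_{\D_r^+}\log\|\bT\|\,d^2\eps$ for $r<r_0$.
\end{lemma}
\begin{proof}
We have $\log\|\bT(iy)\|=|\bV|y+O(y^2)$. Comparing $\log\|\bT\|$ with the harmonic function in $\D_s^+$ that has the same boundary values, we get $|\bV|\le\frac{2}{\pi s}\int_0^\pi\log\|\bT(se^{i\alpha})\|\sin\alpha\,d\alpha$. Multiply by $s^2$ and integrate over $0<s<r$.
\end{proof}

\subsection{Invariant lines and potentials}\label{ssec:lines}
From now on $\eps\in\D_{r_0}^+$.

\begin{lemma}\label{lem:one}
Let $\bS$ be uniform, $\bL=\bL^\pm(\bS)$, $b=\Im\vartheta^\pm$, and let $\bv$, $\bv'$ be fixed unit vectors.
\begin{enumerate}[(i)]
\item The law of $\log\|\bL\bv\|$ does not depend on $\bv$, and its mean is $\gamma^\pm=b\coth2b-\frac12$. Moreover, $\bigl|\log\|\bL\bv\|\bigr|\le Cy$ and $\bigl|\log\|\bL\bv\|-\log\|\bL\bv'\|\bigr|\le Cy\,d(\bv,\bv')$.
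\item The expected distance between the lines $\bL\bv$ and $\bL\bv'$ is at most $e^{-cy^2}d(\bv,\bv')$.
\item Both $\gamma^+$ and $\gamma^-$ solve \eqref{eq:pde}. The functions $\gamma^\pm/y^2$ are real-analytic near $0$, and
$\gamma^\pm=\frac23y^2\bigl(1\mp4\tau\Re\eps+O(|\eps|^2)\bigr)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $b/y=1\mp2\tau\Re\eps+O(|\eps|^2)$ is real-analytic. The matrix $\bL$ is normal, with singular values $e^{\pm b}$ and uniformly distributed eigenlines. So $\|\bL\bv\|^2$ is uniform on $[e^{-2b},e^{2b}]$. Together with $\bL^*\bL=1+O(y)$ this gives (i).

Since $\det\bL=1$, the distance in (ii) equals $d(\bv,\bv')/(\|\bL\bv\|\,\|\bL\bv'\|)$. Now use the Cauchy--Schwarz inequality and $\E\|\bL\bv\|^{-2}=2b/\sinh2b$.

For (iii), put $\Pi=(1\pm\tau\eps)^2+\eps^2$. Then $d\vartheta^\pm/d\eps=1/\Pi$ and $\sinh2b=2y/|\Pi|$. The second derivative of $\gamma^\pm$ with respect to $b$ is $8\gamma^\pm/\sinh^22b$, and $b$ is harmonic. Hence $\Delta\gamma^\pm=8\gamma^\pm/(|\Pi|\sinh2b)^2=2\gamma^\pm/y^2$. The expansion follows from $\gamma^\pm=\frac23b^2+O(b^4)$.
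\end{proof}

Put $\gamma=\gamma^++\gamma^-$ and $X=t(\gamma^--\gamma^+)/\gamma=t\,(4\tau\Re\eps+O(|\eps|^2))$. For small $r_0$,
\begin{equation}\label{eq:X}
\gamma\asymp y^2,\quad \gamma\le 1,\quad |X|\le Ct|\eps|,\quad |\nabla X|+|\nabla^2X|\le Ct,\quad \frac{\partial X}{\partial\Re\eps}\ge ct,\quad \Delta(\gamma X)=X\Delta\gamma .
\end{equation}

By Lemma~\ref{lem:one}(ii) and the identity $\bL^\pm(\bS)^{-1}=\bL^\pm(-\bS)$, the following limits of lines exist almost surely for each $\eps$, and do not depend on $\bv$:
\begin{equation*}
\be_x=\lim_{x'\to-\infty}\bL_x\bL_{x-1}\cdots\bL_{x'}\bv,\qquad
\tilde{\be}_x=\lim_{x'\to+\infty}\bL_{x+1}^{-1}\bL_{x+2}^{-1}\cdots\bL_{x'}^{-1}\bv .
\end{equation*}
They are independent, uniform on $\mathbb{CP}^1$, and jointly measurable in $\eps$ and the spins. We will only integrate functions of these lines against countably many non-random measures in $\eps$, so no continuity in $\eps$ is needed.

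For a vertex $\va=(n,t)$, let $\be(\va)$ and $\tilde\be(\va)$ be these lines for $x=2n$ at time $t$. By \eqref{eq:LL}, a half-step does not change the lines on the bonds that separate the updated pairs. Therefore $\bT(\vb,\va)$ maps $\be(\va)$ to $\be(\vb)$ and $\tilde\be(\va)$ to $\tilde\be(\vb)$. Define
\begin{equation*}
\phi(\va)=\log\|\bT(\va,\vo)\be(\vo)\|,\qquad
\tilde\phi(\va)=-\log\|\bT(\va,\vo)\tilde\be(\vo)\|,\qquad
\omega(\va)=-\log d(\be(\va),\tilde\be(\va)).
\end{equation*}

\begin{lemma}\label{lem:pot}
The following holds for all $q\ge1$.
\begin{enumerate}[(i)]
\item The increment $\phi(n+k,t)-\phi(n,t)$, $k\ge0$, is independent of the spins at the sites $x\le2n$ at time $t$. It has mean $k\gamma$ and differs from it by at most $Cy\sqrt{qk}$ in $L^q$. The same holds for $\tilde\phi$, with independence of the sites $x>2(n+k)$.
\item $\|\omega(\va)\|_q\le Cq$.
\item $\E\,\phi(n,t)=\gamma\,(n-X)$, and $\eta=\phi(0,t)+\gamma X$ satisfies $\|\eta\|_q\le C\sqrt{qt}$.
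\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:one}(i), the variable $\xi_x=\log\|\bL_x\be_{x-1}\|$ is independent of the spins to the left of $x$ and is bounded by $Cy$. So (i) follows from Hoeffding's inequality. Part (ii) holds because $e^{-2\omega}$ is uniform on $[0,1]$.

The change of $\phi(n,\cdot)$ in one time step is $\xi'_{2n}-\xi_{2n}$, where the prime refers to the configuration after the first half-step. Its mean is $\gamma^+-\gamma^-$, which gives $\E\,\phi(n,t)$. Next, write
\begin{equation*}
\phi(0,t)=\frac1t\sum_{n=1}^t\Bigl(\phi(n,0)-[\phi(n,t)-\phi(0,t)]\Bigr)+\sum_{\text{steps}}\frac1t\sum_{n=1}^t(\xi'_{2n}-\xi_{2n}).
\end{equation*}
After centering, the first sum has norm at most $C\sqrt{qt}$, and each of the $t$ steps contributes at most $C\sqrt{q/t}$.
\end{proof}

\begin{lemma}\label{lem:norm}
Put $s=\phi(\vb)-\phi(\va)$, $\tilde s=\tilde\phi(\vb)-\tilde\phi(\va)$, $\delta=s+\tilde s$ and $\Lambda=\log\|\bT(\vb,\va)\|$.
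\begin{enumerate}[(i)]
\item $\tilde s=s+\omega(\va)-\omega(\vb)$, and $|s|\le\Lambda\le|s|+\omega(\va)+\omega(\vb)+1$.
\item The error $E=\Lambda-s-\omega(\va)$ satisfies $|E|\le1+\omega(\va)+\max(-\delta,0)$, and $|E|\le2e^{-\delta}$ if $\delta\ge1$. The same bounds, with $-\delta$ in place of $\delta$, hold for $\tilde E=\Lambda+\tilde s-\omega(\va)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The identity in (i) expresses $\det\bT=1$. In the basis $\be(\va)$, $\tilde\be(\va)$ the matrix $\bT$ is a sum of two rank-one matrices, of norms $e^{\omega(\va)+s}$ and $e^{\omega(\va)-\tilde s}$. Also $\Lambda\ge\max(|s|,|\tilde s|)$, since $\|\bT^{-1}\|=\|\bT\|$. All the bounds follow from these two facts and the triangle inequality.
\end{proof}

\subsection{Several values of the spectral parameter}\label{ssec:several}
Conditioning on a rare event can make $\omega$ large at one value of $\eps$. The next Theorem will show that it cannot do so at many values at once. We prove it by moving an auxiliary divisor through the chain. The argument is analogous to the use of Burke's theorem for queues in series, \cite{OY01,FM07}.

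\begin{theorem}\label{thm:joint}
Let $\eps_1,\dots,\eps_k\in\D_{r_0}^+$ be distinct, and put $\Theta=\prod_{i<j}|\eps_j-\bar\eps_i|^2/|\eps_j-\eps_i|^2$. Then for every vertex $\va$:
\begin{enumerate}[(i)]
\item the lines $\be(\va;\eps_1),\dots,\be(\va;\eps_k)$ have a joint density at most $\Theta$ with respect to the uniform law;
\item $\E\exp\sum_j\omega(\va;\eps_j)\le2^k\Theta$.
\end{enumerate}
\end{theorem}
\begin{proof}
We may take $\va=\vo$. We prove (i) by induction on $k$, the case $k=1$ being known. Put $z_j=1/\eps_j$. The matrix $\bL_x$ is a scalar multiple of $z+\bA_x$, where $\bA_x=\pm\tau+\bS_x$. Let $z+\bP_x$ be the elementary divisor with the zero $z_1$ for which the range of $z_1+\bP_x$ is $\be_x(\eps_1)$. Since $|\bP_{x-1}|=|z_1|>|\bA_x|$, Lemma~\ref{lem:flip} applies and gives
\begin{equation}\label{eq:darboux}
(z+\bA_x)(z+\bP_{x-1})=(z+\bP_x)(z+\bA_x^\sharp),\qquad \bA_x^\sharp=\pm\tau+\bS_x^\sharp .
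\end{equation}
Here the first factor on the right is identified by comparing the ranges at $z=z_1$.

Fix $x'<0$. The variables $\bS^\sharp_{x'+1},\dots,\bS^\sharp_{x-1},\bP_{x-1}$ are independent of $\bS_x$. So Lemma~\ref{lem:flip}(ii) shows, by induction on $x$, that $\bS^\sharp_{x'+1},\dots,\bS^\sharp_x,\bP_x$ are independent and uniform. Thus $(\bS^\sharp_x)_{x\le0}$ is a chain of independent uniform spins, and it is independent of $\bP_0$. Let $\be_0^\sharp$ be its invariant line. By \eqref{eq:darboux}, at $\eps=\eps_j$ with $j\ge2$,
\begin{equation*}
\bL_0\cdots\bL_{x'+1}(z_j+\bP_{x'})\bv=(z_j+\bP_0)\,\bL^\sharp_0\cdots\bL^\sharp_{x'+1}\bv .
\end{equation*}
The vector $(z_j+\bP_{x'})\bv$ is independent of the matrices that act on it. Letting $x'\to-\infty$ and using Lemma~\ref{lem:one}(ii), we get the equality of lines $\be_0(\eps_j)=(z_j+\bP_0)\be^\sharp_0(\eps_j)$.

The singular values of $z_j+\bP_0$ are $|z_j-z_1|$ and $|z_j-\bar z_1|$. So this matrix and its inverse act on $\mathbb{CP}^1$ with Jacobian at most $|\eps_j-\bar\eps_1|^2/|\eps_j-\eps_1|^2$. Now condition on $\bP_0$, that is, on the uniform line $\be_0(\eps_1)$, and apply the induction hypothesis to $\be^\sharp_0$. This proves (i).

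For (ii), condition on the lines $\tilde\be$, apply (i), and use $\E\,d(\bv,\bv')^{-1}=2$ for uniform $\bv$.
\end{proof}

\section{The Equilibrium Case}\label{sec:equil}

This section bounds the fluctuation $\eta=\phi(0,t)-\E\,\phi(0,t)$. The constants must not depend on $p$, since the growth of the moments in $p$ determines the tail exponent. Put $\theta=0.63$. What matters about this number is that $1/2<\theta<2/3$.

\begin{theorem}\label{thm:moments}
For all $t\ge1$ and $p\ge1$:
\begin{enumerate}[(i)]
\item $\|\eta(\eps)\|_p\le Cp\,\bigl(1+t|\eps|^3/p\bigr)^{\theta}$ for $\eps\in\D_{r_0}^+$;
\item $\|\bJ_t(0)\|_p\le Cp^{2/3}t^{1/3}$.
\end{enumerate}
\end{theorem}

It is enough to treat $p\ge201$, and we assume this until the end of the section.

\subsection{Test functions and concentration}\label{ssec:test}
Fix $\eps_0\in\D^+_{r_0/2}$ and a number $U\ge\max(U_0,\,t|\eps_0|^3/p)$, where $U_0$ is a large constant. Put
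\begin{equation*}
D=U^{1/2},\qquad R=U^{1/100},\qquad\text{so that}\qquad U^\theta=DR^{13}.
\end{equation*}
Let $y_0=\Im\eps_0$ and $\gamma_0=\gamma(\eps_0)$. We use the coordinate $w=(\eps-\eps_0)/y_0$ on the disc $\mathcal{B}=\{|w|\le1/2\}$. There $\gamma\asymp\gamma_0$, and we fix a constant $c_0>0$ with $\gamma\ge c_0\gamma_0$.

If $g$ has compact support and its distributional Laplacian is a finite measure, we write
\begin{equation*}
\langle g,F\rangle=\int F\,d(\Delta g).
\end{equation*}
For smooth $F$ this equals $\int g\,\Delta F$. By mollification, $\langle g,F\rangle\ge0$ if $g\ge0$ and $F$ is continuous and subharmonic.

A \emph{test function of radius} $\rho\le1/2$ is the Green function $\chi\ge0$ of the disc $|w|<\rho$ with a pole $w_1$, $|w_1|\le\rho/2$, extended by zero. We normalize it so that $\langle\chi,F\rangle$ is the Poisson integral of $F$ at $w_1$ minus $F(w_1)$. Then
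\begin{equation}\label{eq:chi}
\chi\le\log_+\frac{2\rho}{|w-w_1|},\qquad \int|\nabla\chi|\,d^2w\le C,\qquad 0\le I_\chi:=\langle\chi,\gamma\rangle/\gamma_0\le C\rho^2 .
\end{equation}

Let $N_0=\lceil R/\gamma_0\rceil$, and let $\Xi_i=\phi(iN_0,t)-\phi((i-1)N_0,t)$ be the increment of $\phi$ over the $i$-th block of $2N_0$ sites.

\begin{lemma}\label{lem:conc}
Let $i$ run over a set of $n$ integers. Let $g_i=\chi\psi_i$, where the $\psi_i$ are smooth and non-random, $|\psi_i|\le1$, and the total variation of $\Delta g_i$ is at most $A$. Then for $q\ge1$,
\begin{equation*}
\Bigl\|\sum_i\langle g_i,\Xi_i-N_0\gamma\rangle\Bigr\|_q\le CR\sqrt{qn}+CA\sqrt R\,\bigl(q+ne^{-cR}\bigr).
\end{equation*}
The same holds for the increments of $\tilde\phi$.
\end{lemma}
\begin{proof}
Let $\bW_i$ be the holonomy of the $i$-th block, and let $\mathcal{F}_i$ be generated by the spins at time $t$ up to its right end. Fix a unit vector $\bv$ and put
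\begin{equation*}
F_i=\log\|\bW_i\bW_{i-1}\bv\|,\qquad F_i'=\log\|\bW_{i-1}\bv\|,\qquad \Xi_i'=F_i-F_i' .
\end{equation*}
The functions $F_i$, $F_i'$ and $\gamma$ are subharmonic, and $\chi\pm g_i\ge0$. Hence
\begin{equation*}
|\langle g_i,\Xi_i'-N_0\gamma\rangle|\le\langle\chi,F_i+F_i'+N_0\gamma\rangle .
\end{equation*}
The total variation of $\Delta\chi$ is $2$. By Lemma~\ref{lem:one}(i) and Hoeffding's inequality, the right side has $L^q$ norm at most $CR\sqrt q$. So the variables $\langle g_i,\Xi_i'-N_0\gamma\rangle$ are sub-Gaussian on the scale $R$. They are centered, and those with indices of the same parity are independent. Their sum therefore has norm at most $CR\sqrt{qn}$.

The difference $\Xi_i-\Xi_i'$ is a sum over the sites $x$ of the block of the martingale differences $\log\|\bL_x\be_{x-1}\|-\log\|\bL_x\bv_{x-1}\|$. Here $\bv_{x-1}$ is the normalized image of $\bv$, transported from the beginning of block $i-1$. Each term is at most $Cy\,d(\be_{x-1},\bv_{x-1})$ in absolute value. By Lemma~\ref{lem:one}(ii), this distance has conditional mean at most $e^{-cR}$ given $\mathcal{F}_{i-2}$. Thus $Z=|\Xi_i-\Xi_i'|/\sqrt R$ satisfies $\E[Z^2|\mathcal{F}_{i-2}]\le Ce^{-cR}$, and Azuma's inequality gives $\E[e^{2Z}|\mathcal{F}_{i-2}]\le C$. Since $e^Z\le1+Ze^Z$,
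\begin{equation*}
\E[e^Z\,|\,\mathcal{F}_{i-2}]\le1+Ce^{-cR}.
\end{equation*}
By Jensen's inequality the same bound holds for $Z_i=|\langle g_i,\Xi_i-\Xi_i'\rangle|/(A\sqrt R)$, which is $\mathcal{F}_i$-measurable. For the sum over indices of one parity we get $\E\exp\sum Z_i\le\exp(Cne^{-cR})$, and so $\|\sum Z_i\|_q\le C(q+ne^{-cR})$. This proves the estimate. For $\tilde\phi$, read the chain from right to left.
\end{proof}

\begin{lemma}\label{lem:sup}
Let $b\ge2$, and suppose that $\|Y_k\|_q\le p|k|/6+b(p+q)$ for all $k\in\mathbb{Z}$ and $q\ge1$. Then $Z=\sup_k(|Y_k|-p|k|)$ satisfies $\|Z\|_p\le Cpb\log b$.
\end{lemma}
\begin{proof}
Note that $Z\ge0$. By Markov's inequality, $|Y_k|$ exceeds $p|k|/2+eb(p+q)$ with probability at most $e^{-q}$. Take $q=u+|k|/(2eb)$ with $u\ge1$ and sum over $k$. This gives $\Prob(Z>eb(p+u))\le Cbe^{-u}$.
\end{proof}

\subsection{The equation for the fluctuation}\label{ssec:equation}
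The next Lemma says that $\eta$ nearly solves \eqref{eq:pde} wherever it is close to a multiple of $\gamma$.

\begin{lemma}\label{lem:key}
Let $\chi$ be a test function of radius $\rho$, and let $\zeta$ be a real random variable with $\|\zeta\|_p\le pU$. Suppose that $\eta'=\eta-\zeta\gamma/\gamma_0$ satisfies $\|\eta'(w)\|_p\le pV$ for $|w|\le\rho$, where $V\le U$. Then
\begin{equation*}
\|\langle\chi,\eta\rangle-\zeta I_\chi\|_p\le Cp\,(\rho^2RV+DR^4).
\end{equation*}
\end{lemma}
\begin{proof}
\emph{Step 1: an inequality with a moving endpoint.} Put $N=N_0\lceil pD/R\rceil$, so that $N\gamma_0\asymp pD$. Let $\vb_j=(jN,t)$ and $M_j=\phi(\vb_j)-\phi(\vb_0)-jN\gamma$. Let $\Lambda_j$, $E_j$, $\tilde E_j$, $\delta_j$ be the quantities of Lemma~\ref{lem:norm} for $\va=\vo$ and $\vb=\vb_j$. Then
\begin{equation}\label{eq:Lambda}
\phi(\vb_j)=\eta+\gamma\,(jN-X)+M_j,\qquad \Lambda_j=\phi(\vb_j)+\omega(\vo)+E_j .
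\end{equation}
Fix a smooth non-decreasing function $\psi$ that equals $0$ on $(-\infty,-1]$ and $1$ on $[0,\infty)$. For $k\in\mathbb{Z}$ define a partition of unity on $\mathcal{B}$ by
\begin{equation*}
\kappa_j=\psi(X/N+k-j)-\psi(X/N+k-j-1),\qquad j\in\mathbb{Z}.
\end{equation*}
By \eqref{eq:X} we have $|X|/N\le CD$. So on the support of $\kappa_j$,
\begin{equation}\label{eq:support}
(k-1)N\le jN-X\le(k+1)N,\qquad |j|\le|k|+CD .
\end{equation}
Each $\Lambda_j$ is subharmonic, so $\sum_j\langle\chi\kappa_j,\Lambda_j\rangle\ge0$. Substitute \eqref{eq:Lambda}. By \eqref{eq:X} and \eqref{eq:support}, the non-random terms contribute $\sum_j\int\chi\kappa_j(jN-X)\Delta\gamma\le(k+1)N\gamma_0I_\chi$. Thus almost surely, for all $k$,
\begin{equation}\label{eq:basic}
0\le\langle\chi,\eta\rangle+(k+1)N\gamma_0I_\chi+\langle\chi,\omega(\vo)\rangle+\mathcal{N}_k+\mathcal{R}_k,
\end{equation}
where $\mathcal{N}_k=\sum_j\langle\chi\kappa_j,M_j\rangle$ and $\mathcal{R}_k=\sum_j\langle\chi\kappa_j,E_j\rangle$.

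\emph{Step 2: estimates uniform in $k$.} Summation by parts gives
\begin{equation*}
\mathcal{N}_k=\sum_j\langle\chi\psi_j,M_j-M_{j-1}\rangle,\qquad \psi_j=\psi(X/N+k-j)-1_{j\le0}.
\end{equation*}
Only the terms with $|j|\le|k|+CD$ are non-zero. Put $\nu=ty_0/N\le CD$. By \eqref{eq:X}, in the coordinate $w$ we have $|\nabla\psi_j|\le C\nu$ and $|\Delta\psi_j|\le C(\nu^2+\nu)$. These derivatives are supported in a strip of area at most $C/\nu$. Expanding $\Delta(\chi\psi_j)$ and using \eqref{eq:chi}, we see that its total variation is at most $C(1+\nu)\log(2+\nu)\le DR$.

Split each $M_j-M_{j-1}$ into blocks and apply Lemma~\ref{lem:conc} with $A=DR$ and $n\le CpD(D+|k|)$. By the inequality of arithmetic and geometric means, for large $U_0$,
\begin{equation*}
\|\mathcal{N}_k\|_q\le p|k|/6+CDR^2(p+q).
\end{equation*}
By Lemma~\ref{lem:pot}, the variable $2|M_k|+\omega(\vb_k)$ satisfies the same bound at each point of $\mathcal{B}$. Lemma~\ref{lem:sup} now gives non-negative random variables $Z'$ and $Z(w)$ such that, for all $k$ and $j$,
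\begin{equation}\label{eq:Z}
|\mathcal{N}_k|\le Z'+p|k|,\qquad 2|M_j|+\omega(\vb_j)\le Z+p|j|,\qquad \|Z'\|_p+\|Z(w)\|_p\le CpDR^3 .
\end{equation}
Let $\mathfrak{m}$ be the probability measure on $|w|\le\rho$ proportional to $|\Delta\chi|+(|\nabla\chi|+\chi)\,d^2w$. It is non-random, and $|\Delta(\chi\kappa_j)|\le CU\mathfrak{m}$ for all $j$ and $k$.

\emph{Step 3: the choice of $k$.} With a large constant $C_1\ge1$, put
\begin{equation*}
Y=2|\eta'|+Z+\omega(\vo)+C_1(pD+|\zeta|/D),\qquad \bar Y=\|Y\|_{L^p(\mathfrak{m})},\qquad H=2R\bar Y/c_0 .
\end{equation*}
By Fubini's theorem, $\|\bar Y\|_p\le Cp(V+DR^3)$. Take the random integer $k=\lceil(H-\zeta)/(N\gamma_0)\rceil+1$. Then
\begin{equation}\label{eq:k}
p|k|\le Cp+C(H+|\zeta|)/D .
\end{equation}
On the support of $\chi\kappa_j$, equations \eqref{eq:Lambda} and \eqref{eq:support} give $\phi(\vb_j)\ge c_0H-|\eta'|-|M_j|$. Also $\delta_j=2\phi(\vb_j)+\omega(\vo)-\omega(\vb_j)$. Hence, by \eqref{eq:support}, \eqref{eq:Z} and \eqref{eq:k}, for large $C_1$ and $U_0$,
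\begin{equation*}
\delta_j\ge2c_0H-2|\eta'|-Z-p|j|\ge c_0H-Y=2R\bar Y-Y .
\end{equation*}
Now apply Lemma~\ref{lem:norm}(ii). Where $Y\le R\bar Y$ we have $\delta_j\ge D$, so $|E_j|\le2e^{-D}$. Elsewhere $|E_j|\le3Y$, and since $p\ge201$,
\begin{equation*}
\int Y\,1_{Y>R\bar Y}\,d\mathfrak{m}\le R^{1-p}\,\bar Y\le U^{-2}\bar Y .
\end{equation*}
Each point lies in the supports of at most three $\kappa_j$. Therefore $|\mathcal{R}_k|\le C\bar Y/U$.

Since $(k+1)N\gamma_0\le H-\zeta+CpD$, inequality \eqref{eq:basic} becomes
\begin{equation*}
\zeta I_\chi-\langle\chi,\eta\rangle\le C\rho^2(H+pD)+|\langle\chi,\omega(\vo)\rangle|+Z'+p|k|+C\bar Y/U .
\end{equation*}
By \eqref{eq:Z}, \eqref{eq:k} and $V\le U$, the right side has $L^p$ norm at most $Cp(\rho^2RV+DR^4)$.

\emph{Step 4: the opposite inequality.} Put $\tilde M_j=\tilde\phi(\vb_j)-\tilde\phi(\vb_0)-jN\gamma$. By Lemma~\ref{lem:norm},
\begin{equation*}
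\Lambda_j=-\eta-\gamma\,(jN-X)-\tilde M_j+\omega(\vb_0)+\tilde E_j .
\end{equation*}
As in Step 1 we get
\begin{equation*}
0\le-\langle\chi,\eta\rangle-(k-1)N\gamma_0I_\chi+\langle\chi,\omega(\vb_0)\rangle-\tilde{\mathcal{N}}_k+\tilde{\mathcal{R}}_k,
\end{equation*}
where the last two terms are formed from $\tilde M_j$ and $\tilde E_j$. Step 2 applies to $\tilde{\mathcal{N}}_k$ without change. Take $k=\lfloor(-H-\zeta)/(N\gamma_0)\rfloor-1$, with the same $H$. On the support of $\chi\kappa_j$ we now have $\phi(\vb_j)\le-c_0H+|\eta'|+|M_j|$, and so $-\delta_j\ge2R\bar Y-Y$. Thus $|\tilde{\mathcal{R}}_k|\le C\bar Y/U$. Since $-(k-1)N\gamma_0\le H+\zeta+CpD$, we obtain an upper bound of the same size for $\langle\chi,\eta\rangle-\zeta I_\chi$.
\end{proof}

\begin{corollary}\label{cor:mean}
Suppose that $\|\eta\|_p\le3pU^\theta$ on $\mathcal{B}$. Let $\mathcal{A}$ be the average over the circle $|w|=\rho$, where $\rho=R^{-4}$. Then
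\begin{equation*}
\bigl\|\mathcal{A}\eta-(1+\rho^2/2)\,\eta(\eps_0)\bigr\|_p\le C\rho^2\,pU^\theta/R .
\end{equation*}
\end{corollary}
\begin{proof}
First apply Lemma~\ref{lem:key} with $\zeta=0$, radius $R^{-2}$ and any pole $|w_1|\le\rho$. It shows that $\eta(w_1)$ differs from its Poisson integral by at most $CpU^\theta R^{-3}$ in $L^p$. The harmonic measures from $w_1$ and from $0$ differ by $O(R^{-2})$ in total variation, and $\gamma(w_1)/\gamma_0=1+O(\rho)$. Hence
\begin{equation*}
\|\eta-\eta(\eps_0)\gamma/\gamma_0\|_p\le CpU^\theta R^{-2}\qquad\text{for }|w|\le\rho .
\end{equation*}
Now apply Lemma~\ref{lem:key} with radius $\rho$, pole $0$, $\zeta=\eta(\eps_0)$ and $V=CU^\theta R^{-2}$. Here $\langle\chi,\eta\rangle=\mathcal{A}\eta-\eta(\eps_0)$, and $I_\chi=\rho^2/2+O(\rho^3)$ because $\gamma$ solves \eqref{eq:pde}. It remains to note that $DR^4=\rho^2U^\theta/R$.
\end{proof}

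\subsection{The maximum principle}\label{ssec:max}
Put $\beta=3\theta=1.89$ and $B_0(\eps)=y^\beta+|\eps|^\beta/100$. Since $\beta<2$,
\begin{equation}\label{eq:barrier}
y^2\Delta B_0\le\bigl(\beta(\beta-1)+\beta^2/100\bigr)y^\beta\le1.72\,B_0 .
\end{equation}
So $B_0$ is a strict supersolution of \eqref{eq:pde}.

\begin{proof}[Proof of Theorem~\ref{thm:moments}]
Let $B=1+(t/p)^\theta B_0$, and let $\mathcal{M}$ be the supremum of the ratio $\|\eta\|_p/(pB)$ over $\D_{r_0}^+$. By Lemma~\ref{lem:pot}(iii), $\mathcal{M}$ is finite, and the ratio is bounded by a constant for $|\eps|\ge r_0/2$.

Suppose that $\mathcal{M}$ exceeds a sufficiently large constant. For $\eps_0\in\D^+_{r_0/2}$ define $U$ by $U^\theta=\mathcal{M}B(\eps_0)$. Then $U\ge\max(U_0,t|\eps_0|^3/p)$. Corollary~\ref{cor:mean} applies, because $B\le3B(\eps_0)$ on $\mathcal{B}$. By \eqref{eq:barrier}, $\mathcal{A}B\le(1+0.43\rho^2+C\rho^3)B(\eps_0)$. Therefore
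\begin{equation*}
(1+\rho^2/2)\,\|\eta(\eps_0)\|_p\le p\mathcal{M}B(\eps_0)\bigl(1+0.43\rho^2+C\rho^2/R\bigr).
\end{equation*}
As $R$ is large, the ratio at $\eps_0$ is at most $(1-\rho^2/100)\mathcal{M}$. For fixed $t$ and $p$ the function $B$ is bounded, so $\rho$ is bounded below uniformly in $\eps_0$. This contradicts the definition of $\mathcal{M}$ and proves (i).

For (ii), put $r=(p/t)^{1/3}$. If $r\ge r_0$, use the trivial bound $|\bJ_t(0)|\le2t$. Otherwise $|\gamma X|\le Cp$ and $\|\eta\|_p\le Cp$ on $\D_r^+$. By Lemmas~\ref{lem:pot}(ii) and~\ref{lem:norm}(i), the variable $\log\|\bT((0,t),\vo)\|$ has $L^p$ norm at most $Cp$ there. Lemma~\ref{lem:schwarz} and \eqref{eq:taylor} give $\|\bJ_t(0)\|_p\le Cp/r$.
\end{proof}

\section{The Magnetized Case}\label{sec:magn}

We now condition the initial spins in a window to have a large sum, and show that the window loses most of it. We then deduce the main Theorem.

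\subsection{Subharmonic limits}\label{ssec:limits}
We use two standard facts. First, a sequence of non-negative subharmonic functions that is bounded in $L^1$ is locally uniformly bounded, and has a subsequence converging in $L^1_{\mathrm{loc}}$ to a subharmonic function, \cite[Theorem~4.1.9]{Hor90}. The second fact is Kato's inequality, \cite[Lemma~A.1]{Bre84}: if $v,f\in L^1_{\mathrm{loc}}$ and $\Delta v\ge f$, then $\Delta\max(v,0)\ge1_{v>0}f$.

In this section $w$ is a rescaled spectral parameter, $y=\Im w$, and $\Gamma=\frac43y^2$. Note that $\Gamma$ solves \eqref{eq:pde}.

\begin{lemma}\label{lem:rigid}
Let $f$ be a real measurable function on $\D_2^+$. Suppose that for every rational $\mu\ge0$ the function $|f+\mu\Gamma|$ coincides almost everywhere with a subharmonic function. Then, after a change of $f$ on a null set, the set $\{f<0\}$ is open and $f$ solves \eqref{eq:pde} there.
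\end{lemma}
\begin{proof}
Taking $\mu=0$ shows that $f$ is locally essentially bounded. So on any relatively compact open set, $f+\mu\Gamma$ is positive for large $\mu$, and hence subharmonic. Thus $f$ has an upper semicontinuous version, and $\Delta f$ is locally bounded below. On the open set $\{f<0\}$ the function $-f$ also agrees almost everywhere with a subharmonic function. So there $\Delta f$ is locally bounded and $f$ is continuous.

Let $w_1$ be a point of this set, and choose rationals $0\le\mu<-f(w_1)/\Gamma(w_1)<\mu'$. Near $w_1$ both $f+\mu'\Gamma$ and $-f-\mu\Gamma$ are positive, and hence subharmonic. This gives $-\mu'\Delta\Gamma\le\Delta f\le-\mu\Delta\Gamma$ near $w_1$. Since $\mu'-\mu$ can be arbitrarily small, $\Delta f=(f/\Gamma)\Delta\Gamma=2y^{-2}f$ at every Lebesgue point of $\Delta f$.
\end{proof}

\subsection{Relaxation of a magnetized window}\label{ssec:window}
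Recall that $\bSig_t$ is the total spin at the sites $1,\dots,2\ell$ at time $t$. For small $m>0$ put $h=m^2\ell$, and let $\mathcal{E}$ be the event that the third component of $\bSig_0$ is at least $m\ell$. For $h\ge1$,
\begin{equation}\label{eq:cost}
\Prob(\mathcal{E})\ge e^{-Ch}.
\end{equation}
Indeed, split the window into $\lceil h\rceil$ groups of sites, of sizes comparable to $m^{-2}$. By the central limit theorem, the average of the third components in each group is at least $m/2$ with probability at least $c$.

\begin{theorem}\label{thm:melt}
There are positive constants $K$, $h_0$, $m_0$ with the following property. Let $\ell$, $t$ be positive integers and $m=K\ell/t$. If $m\le m_0$ and $h\ge h_0$, then
\begin{equation*}
\Prob\bigl(|\bSig_t|<m\ell/2\ \big|\ \mathcal{E}\bigr)\ge1/2 .
\end{equation*}
\end{theorem}
\begin{proof}
Suppose not. Then for each integer $K\ge1$ there is a sequence of pairs $(\ell,t)$ along which $m\to0$, $h\to\infty$, and
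\begin{equation}\label{eq:stuck}
|\bSig_t|\ge m\ell/2
\end{equation}
with conditional probability greater than $1/2$. Note that $tm^3=Kh$. We first pass to the limit along this sequence, and then let $K\to\infty$. The constants $C$ below do not depend on $K$.

\emph{Step 1: bounds under the conditioning.} Write $\E'$ for the expectation given $\mathcal{E}$. By \eqref{eq:cost} and the inequalities of H\"older and Jensen, every real random variable $Z$ satisfies
\begin{equation}\label{eq:transfer}
\E'|Z|\le C\|Z\|_h,\qquad \E'Z\le\log\E\,e^Z+Ch .
\end{equation}
Put $\eps=mw$ with $w\in\D_2^+$. Integrals without a specified domain are over $\D_2^+$. Let $\va_0=(0,t)$, $\va_1=(\ell,t)$, $\va_2=(\ell,0)$, and
\begin{equation*}
f_j^h=h^{-1}\phi(\va_j),\qquad u^h=h^{-1}\log\|\bT(\va_1,\va_0)\| .
\end{equation*}
By Lemma~\ref{lem:one}(iii), we have $\ell\gamma/h\to\Gamma$ and $-\gamma X/h\to KF$ uniformly, where $F=-4\tau\,\Gamma\Re w$. Apply \eqref{eq:transfer} together with Theorem~\ref{thm:moments}(i) for $p=h$ and Lemmas~\ref{lem:pot} and~\ref{lem:norm}(i). Far enough along the sequence, Markov's inequality then shows that
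\begin{equation}\label{eq:bounds}
\int|f_0^h-KF|\le CK^\theta,\qquad \int\bigl(u^h+|f_2^h|\bigr)\le C
\end{equation}
with conditional probability at least $9/10$.

\emph{Step 2: the terms $\omega$ are negligible.} Take any translate of the square lattice of mesh $s$, and let $w_i$ be its points in $\D_2^+$. The constant $\Theta$ of Theorem~\ref{thm:joint} does not change when all $\eps_i$ are multiplied by $m$. So that Theorem and \eqref{eq:transfer} give, for every vertex $\va$,
\begin{equation*}
\E'\sum_i\omega(\va;mw_i)\le Ch+C_s,
\end{equation*}
where $C_s$ depends only on $s$. Averaging over the translates, we get $\E'\int\omega(\va)\le s^2(Ch+C_s)$. Since $s$ is arbitrary,
\begin{equation}\label{eq:omega}
h^{-1}\sup_\va\,\E'\int\omega(\va)\to0 .
\end{equation}

\emph{Step 3: the first limit.} For rational $\mu\ge0$ let $\vb_\mu=(-\lfloor\mu\ell\rfloor,0)$ and $\vc_\mu=(\ell+\lfloor\mu\ell\rfloor,0)$. At each $w$, the variables $\phi(\vb_\mu)$ and $\phi(\vc_\mu)-\phi(\va_2)$ are independent of $\mathcal{E}$. The first depends only on the sites $x\le0$, and for the second we use Lemma~\ref{lem:pot}(i). By the same Lemma, after division by $h$ they converge in mean to $-\mu\Gamma$ and $\mu\Gamma$.

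Combine this with \eqref{eq:omega} and Lemma~\ref{lem:norm}(i). For $j=0,1$ we get
\begin{equation}\label{eq:approx}
\begin{aligned}
|f_j^h+\mu\Gamma|&=h^{-1}\log\|\bT(\va_j,\vb_\mu)\|+o(1),\\
|f_2^h-f_j^h+\mu\Gamma|&=h^{-1}\log\|\bT(\va_j,\vc_\mu)\|+o(1),\\
|f_1^h-f_0^h|&=u^h+o(1),
\end{aligned}
\end{equation}
where the $L^1(\D_2^+)$ norms of the errors tend to zero in conditional probability. There are countably many of these errors. So for each large member of the sequence we can select one configuration, in such a way that \eqref{eq:stuck} and \eqref{eq:bounds} hold and every error tends to zero. From now on we use these configurations.

The main terms on the right in \eqref{eq:approx} are subharmonic in the whole disc $\D_2$, symmetric under conjugation, and bounded in $L^1$. Pass to a subsequence along which they all converge in $L^1_{\mathrm{loc}}(\D_2)$ and almost everywhere, and along which the errors tend to zero almost everywhere. A real number $f$ is recovered from $|f|$ and $|f+\Gamma|$ by the formula $2\Gamma f=|f+\Gamma|^2-|f|^2-\Gamma^2$. Hence $f_0^h$, $f_1^h$, $f_2^h$ converge almost everywhere to some functions $f_0$, $f_1$, $f_2$. The four functions $f_0$, $f_1$, $f_2-f_0$, $f_2-f_1$ satisfy the hypothesis of Lemma~\ref{lem:rigid}. The subharmonic limit $u_K$ of $u^h$ equals $|f_1-f_0|$ almost everywhere. By Fatou's lemma, the limits satisfy \eqref{eq:bounds}.

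By Lemma~\ref{lem:rigid}, the set
\begin{equation*}
G_K=\{f_0<0,\ f_1<0\}\cup\{f_2-f_0<0,\ f_2-f_1<0\}
\end{equation*}
is open up to a null set, and $f_1-f_0$ solves \eqref{eq:pde} on it. Kato's inequality on $G_K$ and the subharmonicity of $u_K$ give
\begin{equation}\label{eq:subsol}
\Delta u_K\ge2y^{-2}\,1_{G_K}u_K\qquad\text{in }\D_2^+ .
\end{equation}
Outside $G_K$ we have $\max(f_0,f_1)\ge0$ and $\min(f_0,f_1)\le f_2$, so $|f_0|\le|f_2|+u_K$. Hence \eqref{eq:bounds} implies
\begin{equation*}
\int_{\D_2^+\setminus G_K}|F|\le CK^{\theta-1}.
\end{equation*}
Since $F\ne0$ almost everywhere, the area of $\D_2^+\setminus G_K$ tends to zero as $K\to\infty$.

Finally, Lemma~\ref{lem:schwarz} with radius $mr$ and \eqref{eq:taylor} give $|\bSig_t|\le2m\ell\,r^{-3}\int_{\D_r^+}u^h$. So by \eqref{eq:stuck},
\begin{equation}\label{eq:linear}
\int_{\D_r^+}u_K\ge r^3/4\qquad\text{for }0<r\le1 .
\end{equation}

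\emph{Step 4: the second limit.} By \eqref{eq:bounds}, a subsequence of the $u_K$ converges in $L^1_{\mathrm{loc}}(\D_2)$ to a subharmonic function $u$, and all these functions are uniformly bounded on $\D_{3/2}$. The limit satisfies \eqref{eq:linear}. By \eqref{eq:subsol} it also satisfies $\Delta u\ge2y^{-2}u$ in $\D_{3/2}^+$.

Choose $C$ so large that $CB_0(w)\ge u(w)$ for $1\le|w|<3/2$, $y>0$. For $s>0$ put $v=u-CB_0-s/y$. The function $1/y$ solves \eqref{eq:pde}, so \eqref{eq:barrier} gives $\Delta v\ge2y^{-2}v$. By Kato's inequality, $\max(v,0)$ is subharmonic in $\D^+_{3/2}$. It has compact support there, so it vanishes. Letting $s\to0$, we get $u\le C|w|^\beta$, and hence $\int_{\D_r^+}u\le Cr^{2+\beta}$. Since $\beta>1$, this contradicts \eqref{eq:linear} for small $r$.
\end{proof}

\subsection{The tails and the dynamical criticality}\label{ssec:tails}
The two halves of the argument now give \eqref{eq:main}.

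\begin{theorem}\label{thm:main}
For every $\tau>0$ there are positive constants $c$, $C$, $t_0$ such that:
\begin{enumerate}[(i)]
\item $\Prob(|\bJ_t(0)|\ge at^{1/3})\le Ce^{-ca^{3/2}}$ for all $t\ge1$ and $a\ge0$;
\item $\Prob(J_t\ge at^{1/3})\ge ce^{-Ca^{3/2}}$ for all $t\ge t_0$ and $0\le a\le ct^{2/3}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (i) follows from Theorem~\ref{thm:moments}(ii) and Markov's inequality, with $p$ a small multiple of $a^{3/2}$.

In part (ii) we may assume, by monotonicity, that $a$ exceeds a large constant. With $K$ from Theorem~\ref{thm:melt}, put $\ell=\lceil(4a/K)^{1/2}t^{2/3}\rceil$ and $m=K\ell/t$. Then
\begin{equation*}
m\ell\ge4at^{1/3},\qquad m\asymp a^{1/2}t^{-1/3},\qquad h\asymp a^{3/2}.
\end{equation*}
So Theorem~\ref{thm:melt} applies if $a\le ct^{2/3}$ with $c$ small. By conservation of spin, $\bSig_0-\bSig_t=\bJ_t(\ell)-\bJ_t(0)$. The third component of this vector is at least $2at^{1/3}$ with probability at least $\Prob(\mathcal{E})/2$. In that case the third component of $\bJ_t(\ell)$ or of $-\bJ_t(0)$ is at least $at^{1/3}$. Both have the law of $J_t$. Hence $\Prob(J_t\ge at^{1/3})\ge\Prob(\mathcal{E})/4$, and \eqref{eq:cost} finishes the proof.
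\end{proof}

\begin{corollary}\label{cor:main}
Let $Y_t=t^{-1/3}J_t$.
\begin{enumerate}[(i)]
\item The laws of $Y_t$ are tight. Every limit point $Y$ as $t\to\infty$ is symmetric and satisfies $ce^{-Ca^{3/2}}\le\Prob(Y\ge a)\le Ce^{-ca^{3/2}}$ for all $a\ge0$. In particular, $Y$ is neither Gaussian nor constant.
\item For large $t$ and $-1\le\lambda\le1$ we have $\log\E\,e^{\lambda J_t}\asymp t^{2/3}\lambda^2+t|\lambda|^3$. So every limit point of $t^{-1}\log\E\,e^{\lambda J_t}$ is comparable to $|\lambda|^3$ on $[-1,1]$, and is not three times differentiable at $0$.
\item For large $t$ the entire function $\E\,e^{\lambda J_t}$ has a zero in the disc $|\lambda|\le Ct^{-1/3}$, and no zeros in the disc $|\lambda|\le ct^{-1/3}$.
\item There is $n_0$ such that, for every large $t$, the cumulant of $J_t$ of some even order $4\le n\le n_0$ is at least $ct^{n/3}$ in absolute value. In particular, the largest of these cumulants grows faster than $t$.
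\end{enumerate}
\end{corollary}
\begin{proof}
Part (i) is immediate from Theorem~\ref{thm:main}. Put $\mathcal{G}_t(v)=\E\,e^{vY_t}$. This is an even entire function, and Theorem~\ref{thm:main}(i) gives $|\mathcal{G}_t(v)|\le Ce^{C|v|^3}$. Hence $\mathcal{G}_t(v)=1+O(|v|^2)$ for $|v|\le1$. This gives the upper bound in (ii) and the zero-free disc in (iii).

For real $v$ we have $\mathcal{G}_t(v)\ge1+v^2\,\E Y_t^2/2\ge1+cv^2$. For $|v|\le t^{1/3}$, Theorem~\ref{thm:main}(ii) with $a$ a small multiple of $v^2$ also gives $\mathcal{G}_t(v)\ge ce^{c|v|^3}$. Together these give the lower bound in (ii). An even function that is $O(|\lambda|^3)$ and three times differentiable at $0$ is $o(|\lambda|^3)$, which proves the last claim of (ii).

If the first claim of (iii) fails, then along some sequence $t\to\infty$ the functions $\mathcal{G}_t$ have no zeros in discs whose radii tend to infinity. Along a subsequence, $Y_t$ converges in law to some $Y$, and $\mathcal{G}_t$ converges locally uniformly to $\E\,e^{vY}$. By Hurwitz's theorem this limit has no zeros. It is even and of order at most $3$, so by Hadamard's theorem it equals $e^{sv^2}$ for a constant $s$. This contradicts (i).

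If (iv) fails, then along some sequence $t\to\infty$ all cumulants of $Y_t$ of order at least $3$ tend to zero, the odd ones being zero by symmetry. All moments of $Y_t$ are bounded. So a limit point has the moments of a Gaussian or of a constant, which again contradicts (i).
\end{proof}

\end{document}
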